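\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\UP}{\mathrm{UP}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\inst}{\mathrm{inst}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Er}{Er}
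\DeclareMathOperator{\Coeff}{Coeff}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title[The Moore-Witten conjecture for surfaces with $p_g=0$]
{The Moore-Witten conjecture for surfaces with $p_g=0$ and Mock Theta Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Moore-Witten formula, which expresses Donaldson invariants as a regularized $u$-plane integral plus Seiberg-Witten terms, for every simply connected projective surface with $b_2^+=1$. We allow both gauge groups, every polarization, and $0\le N_f\le 4$ monopole fields with generic masses and arbitrary $\operatorname{spin}_{\C}$-structures. For $\CP^2$ we obtain a closed formula, valid for all masses, in terms of one mock theta function. Its massless cases give the relations conjectured by Malmendier and Ono for $N_f=2,3$, with intersection numbers taken on the Gieseker compactification.
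\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Ramanujan announced the mock theta functions in January 1920, in his last letter to Hardy.

\medskip
\noindent``{\it I discovered very interesting functions recently which I call `Mock' $\vartheta$-functions \dots\ they enter into mathematics as beautifully as the ordinary $\vartheta$-functions.}''
\medskip

One place where they enter is the topology of four-manifolds. Moore and Witten \cite{MW} (see also \cite{LNS}) argued on physical grounds that the Donaldson invariants of a manifold with $b_2^+=1$ are governed by an integral over the base of a family of elliptic curves, the \emph{$u$-plane}. The antiderivatives of its integrand are completed mock theta functions in the sense of Zwegers \cite{Z}. The argument also applies when the gauge field is coupled to $N_f\le 4$ complex spinors, called \emph{monopole fields}. One then integrates equivariant Euler classes of Dirac index bundles over the instanton moduli spaces. The equivariant parameters are called \emph{masses}.

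\begin{conjecture}[Moore and Witten \cite{MW}]
For a simply connected four-manifold with $b_2^+=1$ and for $0\le N_f\le4$, the generating function of the gauge theory is the sum of the regularized $u$-plane integral and of Seiberg-Witten contributions from the singular fibers.
\end{conjecture}

For $N_f=0$ on $\CP^2$, the conjecture was proved by Malmendier and Ono \cite{MO} for $\mathrm{SO}(3)$, and by Griffin, Malmendier and Ono \cite{GMO} for $\mathrm{SU}(2)$. Other rational surfaces are treated in \cite{Ma,KM}. These comparisons rest on formulas for Donaldson invariants due to G\"ottsche, Zagier, Nakajima and Yoshioka \cite{G,GZ,GNY1}.

For $N_f>0$, the evidence known to us is computational. Malmendier and Ono evaluated the massless integrals for $N_f=2,3$ on $\CP^2$ and conjectured their geometric meaning. Aspman, Furrer and Manschot \cite{AFM} extended the integral to arbitrary $\operatorname{spin}_{\C}$-structures and computed it with masses. Dennemann and Manschot \cite{DM} compared it with toric localization at low instanton number. On the geometric side, Kool, Manschot and Thomas \cite{KMT} recently constructed the theory with one monopole field. They list $p_g=0$ and several monopole fields among the open directions.

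We prove the conjecture for algebraic surfaces. Let $Z^J$ be the generating function of the instanton integrals, and let $Z^J_{\ab}$ be the contribution of the reducible monopoles (Section \ref{S2}). Let $Z^J_{\UP}$ be the $u$-plane integral, and let $Z^J_{\SW}$ be the Seiberg-Witten contribution (Section \ref{S4}). For $N_f=4$ the integral is not holomorphic in the coupling $\Lambda$, and $Z^{J,+}_{\UP}$ denotes its holomorphic part. For $N_f\le3$ we put $Z^{J,+}_{\UP}=Z^J_{\UP}$.

\begin{theorem}\label{main}
Let $X$ be a simply connected smooth complex projective surface with $p_g=0$, let $J$ be ample, and let $0\le N_f\le 4$. For every first Chern class $c_1$, all twisting line bundles $L_1,\dots,L_{N_f}$, and generic masses and coupling, we have
\begin{equation}\label{MWformula}
Z^J+Z^J_{\ab}=Z^{J,+}_{\UP}+Z^J_{\SW}.
\end{equation}
More precisely, each coefficient of the right side is meromorphic at $\Lambda=0$, and the left side is its Laurent expansion. If $K_XJ<0$, then $Z^J_{\SW}=0$. If $2K_XJ<(c_1+2L_j)J<0$ for all $j$, and in particular if $N_f=0$, then $Z^J_{\ab}=0$.
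\end{theorem}

The theorem includes the Dolgachev surfaces and surfaces of general type such as Barlow's. For these we know of no earlier proof, even when $N_f=0$.

On $\CP^2$, let $M(-1,k)$ be the moduli space of stable rank two sheaves $\mathcal F$ with $c_1=-H$ and $c_2=k$. Let $V$ be the rank $k$ index bundle with fibers $H^1(\mathcal F(-1))$, normalized as in Section \ref{S2}. We use the mock theta function
\begin{align*}
\mathcal H(\tau)=\sum_{n\ge0}H_nq^{n-\frac18}
&=\frac1{\eta^3}\Big(-E_2+24\sum_{n\ge1}\frac{(-1)^{n-1}nq^{n(n+1)/2}}{1-q^n}\Big)\\
&=q^{-\frac18}(-1+45q+231q^2+770q^3+\cdots).
\end{align*}
The constants $\epsilon,\gamma$ below are defined in (\ref{P}), and the functions $h,q,T$ of $u$ in Section \ref{curves}.

\begin{theorem}\label{plane}
For $0\le N_f\le4$ and all masses, the series
\[
\sum_{k\ge1}\Lambda^k\int_{M(-1,k)}e^{-p\mu(\pt)-s\mu(H)}\prod_{j=1}^{N_f}\Big(\sum_i m_j^{k-i}c_i(V)\Big)
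\]
equals $Z^{H,+}_{\UP}$. Both are given by the following coefficient in the expansion at $u=\infty$:
\begin{equation}\label{closed}
\frac{\epsilon^5e^{-3\gamma s}}{6}\Coeff_{u^{-1}}\Big[h^2\eta^3e^{pu+Ts^2}\sum_{n\ge0}H_nq^{n-\frac18}\cosh\Big(\frac{hs}2\sqrt{1-8n}\Big)\Big].
\end{equation}
\end{theorem}

The function $\mathcal H$ was used to evaluate $u$-plane integrals in \cite{MO2,AFM}. What is new is the equality with intersection numbers.

\begin{corollary}\label{massless}
Let $\mathbf Z^{N_f}_{\UP}(p,s)$ be the massless regularized integrals of \cite[Section 4]{MO}, and put
$\mathcal G_{N_f}(\Lambda)=\sum_k\Lambda^k\int_{M(-1,k)}e^{p\mu(\pt)+s\mu(H)}c_k(V)^{N_f}$. Then
\[
\mathbf Z^2_{\UP}=-e^{2p+s^2}\mathcal G_2(4),\qquad
\mathbf Z^3_{\UP}=-e^{-p-s^2-3\Lambda s/2}\mathcal G_3(\Lambda)\quad\text{with }\Lambda^2=-32 .
\]
\end{corollary}

\begin{remark}
In both cases $|\Lambda|^k=2^{(N_f+2)k/2}$, the factor predicted in \cite{MO}. The conjecture there is phrased with cycles in the Uhlenbeck compactification, and anticipates corrections from the lower strata. We work on the Gieseker compactification, where the only discrepancy, apart from phases, is the displayed exponential. We do not compare the two kinds of cycles. Nor do we treat non-algebraic four-manifolds, or special masses outside Theorem \ref{plane}.
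\end{remark}

The main geometric input is Mochizuki's transition formula for pairs \cite{Mo}. It leads to universal series, which we identify with functions on the Seiberg-Witten curve in Theorem \ref{WOmega}. Such identifications were made for $N_f=0$ in \cite{NY,GNY1} and for $N_f=1$ in \cite{GNY2}. For general $N_f$, the prepotential was found in \cite{NO}, and the gravitational couplings were checked to finite order in \cite{MMZ}. We follow G\"ottsche's idea \cite{G} of determining universal series from blowups and empty moduli spaces, and we combine it with a specialization of the masses that kills all instanton corrections. The use of indefinite theta functions as antiderivatives is due to Korpas and Manschot \cite{KM}. Our passage from rational surfaces to the others is in the spirit of Feehan and Leness \cite{FL}, who determine universal coefficients from examples.

In Section \ref{S2} we define the invariants and recall Mochizuki's formula. In Section \ref{S3} we derive the Seiberg-Witten curves and a blowup formula. The $u$-plane integral is defined in Section \ref{S4}, and it is evaluated for ruled surfaces in Section \ref{S5}. Section \ref{S6} contains the proofs of the results above, and some examples.

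\section{Donaldson invariants with monopoles}\label{S2}

Throughout, $X$ is as in Theorem \ref{main}, $K=K_X$, $\sigma=K^2-8$ is the signature, and $N=N_f$. We identify line bundles with classes in $H^2(X,\Z)$. A class is \emph{positive} if it lies in the component of $\{J^2>0\}$ containing the ample cone. We put $\sgn 0=0$ and
\begin{equation}\label{P}
P(\xi)=\Lambda\prod_{j=1}^N(\xi+m_j)=\sum_{i=0}^4P_i\xi^i,\qquad \epsilon=1-P_4,\qquad \gamma=\frac{P_3}{2\epsilon}.
\end{equation}
We also put $L_0=c_1-K$ and $m_0=0$.

\subsection{The generating function}
Suppose first that $J$ is ample and $c_1J$ is odd. The moduli space $M$ of stable rank two sheaves $\mathcal F$ with Chern classes $c_1,c_2$ is projective and has a virtual class \cite{Mo}. Let $\E$ be a universal sheaf, twisted formally so that $\det\E$ is pulled back from $X$, and let $\pi$ be the projection along $X$. We put $\mu(\alpha)=(c_2(\E)-c_1(\E)^2/4)/\alpha$ and $\Eu(Ve^m)=\sum_im^{\operatorname{rk}V-i}c_i(V)$. For formal variables $p$ and $S\in H_2(X,\C)=H^2(X,\C)$, let
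\begin{gather*}
\Phi(\E)=e^{-p\mu(\pt)-\mu(S)}\prod_{j=1}^N\Eu\big(-R\pi_*(\E\otimes L_j)e^{m_j}\big),\\
Z^J=\sum_{c_2}\Lambda^{-\chi(\mathcal F)}\int_{[M]^{\vir}}\Phi(\E).
\end{gather*}
For $N=0$ these are the classical Donaldson invariants, up to normalization \cite[Corollary 1.4]{KT}.

For $n=(n_0,\dots,n_N)\in\Z^{N+1}$, the \emph{blowup of type $n$} is the blowup $\widehat X$ at a point, with exceptional curve $E$ and with data
\[
\widehat L_i=L_i-n_iE\quad(0\le i\le N),\qquad \widehat S=S-tE .
\]
When $c_1J$ is even, which includes the gauge group $\mathrm{SU}(2)$, we follow the usual practice and define the invariants on the blowup of type $\mathbf 0$:
\begin{equation}\label{even}
Z^J=-\epsilon\lim_{r\to\infty}\Coeff_{t^1}\big[e^{-\gamma t}\widehat Z^{\,rJ-E}\big].
\end{equation}
Each coefficient stabilizes by (\ref{wall}) below.

\subsection{Reducible monopoles}
For $D\in H^2(X,\Z)$ we always write
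\[
D'=c_1-D,\qquad \nu=D-K/2,\qquad \lambda=D-c_1/2=\nu-L_0/2 .
\]
Thus $\chi(D)=\nu^2/2-\sigma/8$. Let $\mathcal I,\mathcal I'$ be the universal ideal sheaves of the Hilbert schemes $X^{[k]},X^{[k']}$. With an equivariant parameter $a$, put $\E_+=\mathcal I(D)e^a$, $\E_-=\mathcal I'(D')e^{-a}$ and $\mathfrak N=-R\mathcal Hom_\pi(\E_+,\E_-)-R\mathcal Hom_\pi(\E_-,\E_+)$. We define
\[
W_D=\sum_{k,k'\ge0}\Lambda^{k+k'-\chi(D)-\chi(D')}\int_{X^{[k]}\times X^{[k']}}\frac{\Phi(\E_+\oplus\E_-)}{\Eu(\mathfrak N)}=W_D^0\,W_D^{\inst},
\]
where the term $k=k'=0$ is
\begin{equation}\label{W0}
W^0_D=\frac{(2a)^{\chi(D-D')}(-2a)^{\chi(D'-D)}\,e^{pa^2+2a\lambda S}}
{\Lambda^{\chi(D)+\chi(D')}\prod_j(m_j+a)^{\chi(D+L_j)}(m_j-a)^{\chi(D'+L_j)}} .
\end{equation}
The masses enter $W^{\inst}_D$ through the Euler classes of the vector bundles $\mathcal O(D+L_j)^{[k]}e^{m_j+a}$ and $\mathcal O(D'+L_j)^{[k']}e^{m_j-a}$. Hence $W_D^{\inst}\in1+\Lambda\Q[m,a^{\pm1},p,S][[\Lambda]]$. We have $W_{D'}(-a)=W_D(a)$, and the order of $W_D$ in $\Lambda$ is $-\lambda^2$ plus a constant. All residues in $a$ are taken coefficientwise in $\Lambda,p,S$.

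If $\chi(D)\ge1$, then exactly one of $D$ and $K-D$ is effective, because $p_g=0$. We put $\kappa(D)=1$ in the first case and $\kappa(D)=-1$ in the second. For positive $J$ we define $Z^J_{\ab}=\sum_{j=1}^NZ^J_{\ab,j}$, where
\[
Z^J_{\ab,j}=\sum_{\chi(D+L_j)\ge1}\big(\kappa(D+L_j)-\sgn\lambda J\big)\Res_{a=-m_j}W_D\,da .
\]
The residue vanishes for the omitted $D$. The sum is finite: for ample $J$ its terms have $DJ$ bounded, and changing $J$ alters only finitely many terms. We also need the series
\[
\Theta^{J,J'}=\frac12\sum_D(\sgn\lambda J-\sgn\lambda J')\,W_D ,
\]
which is odd in $a$ and is a finite sum at each order in $\Lambda$.

If we set $L_N=0$, replace $\Lambda$ by $\Lambda/m_N$, and let $m_N\to\infty$, then $P$, $Z^J$ and $W_D$ become their analogs for $N-1$. We call this \emph{decoupling}.

\subsection{Mochizuki's formula}
In this subsection $N=4$.

\begin{theorem}[Mochizuki \cite{Mo}]\label{Moch}
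If $J$ is ample, $c_1J$ is odd and $(c_1+2L_4-2K)J>0$, then every coefficient of $Z^J+Z^J_{\ab,4}$ is regular at $m_4=0$.
\end{theorem}

\begin{proof}
Mochizuki's formula is usually quoted for $p_g>0$. The transition formula behind it \cite[Section 1.2.1 of the arXiv version]{Mo} has no such hypothesis, and we only translate it.

Fix $c_2$ and $l\ge0$. Let $\mathcal M_\delta$ be the stack of $\delta$-stable pairs, consisting of a sheaf $\mathcal F$ with fixed determinant and a nonzero section of $\mathcal F\otimes L_4$ up to scale. Let $\omega$ be its hyperplane class, and let $\Phi'$ be $\Phi$ without the factor $j=4$. The integral $I_\delta=\int_{[\mathcal M_\delta]^{\vir}}\Phi'\omega^l$ is zero for large $\delta$, since the stack is then empty. The transition formula says that its jumps, as $\delta$ increases, are the terms
\begin{equation}\label{jump}
\Res_{m_4=0}m_4^l\int_{[\mathbb P]^{\vir}\times X^{[k']}}
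\frac{\Phi'(\E_+\oplus\E_-)}{\Eu(\mathfrak N)\Eu(R\pi_*(\E_-\otimes L_4)e^{m_4})}\Big|_{a=\omega_1-m_4}.
\end{equation}
Here $\mathbb P\to X^{[k]}$ parametrizes nonzero sections of $\mathcal I(D+L_4)$ up to scale, and $\omega_1$ is its hyperplane class. Each $(D,k,k')$ with $\lambda J<0$ and the given $c_2$ occurs once.

If a family $\mathcal G$ has $H^2=0$ on all fibers, its space of sections up to scale is the virtual projective bundle of $R\pi_*\mathcal G$ (see \cite[Chapters 5 and 6]{Mo}). The push-forward of $f(\omega)$ is then $\Res_{\omega=0}f(\omega)\Eu(-R\pi_*\mathcal G\,e^\omega)\,d\omega$. This applies to $\mathbb P$, which is empty unless $D+L_4$ is effective, in which case $H^2(D+L_4)=0$. It turns the integral in (\ref{jump}) into the residue at $a=-m_4$ of the $(k,k')$ term of $W_D$. By the slope hypothesis it also applies to $\mathcal M_\delta$ for small $\delta$, and gives $I_\delta=\frac12\Res_{m_4=0}m_4^l\int_{[M]^{\vir}}\Phi$. The factor $\frac12$ comes from the automorphisms $\pm1$.

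Since $l$ is arbitrary, $Z^J+2\sum\Res_{a=-m_4}W_D\,da$ is regular at $m_4=0$, where the sum is over $D$ with $D+L_4$ effective and $\lambda J<0$. The second summand is $Z^J_{\ab,4}$, because the slope hypothesis gives $\lambda J<0$ whenever $K-D-L_4$ is effective.
\end{proof}

We call a series $Z$, depending on $L_4$, \emph{admissible} for a positive class $J$ if:
\begin{enumerate}
\item[(i)] each coefficient of $Z$ in $\Lambda,p,S$ is $m_4^{-L_4(L_4+L_0)}$ times a polynomial in $L_4$ and $m_4^{\pm1}$ over $\Q(m_1,m_2,m_3)$;
\item[(ii)] for every class $L$ and positive class $A$, each coefficient of $Z+Z^J_{\ab,4}$ is regular at $m_4=0$ when $L_4=L+rA$ with $r\gg0$.
\end{enumerate}
If $J$ is ample and $c_1J$ is odd, then $Z^J$ is admissible, by Grothendieck-Riemann-Roch and Theorem \ref{Moch}.

\begin{lemma}\label{unique}
At most one series is admissible for $J$. If $Z$ is admissible for $J'$, then $Z-\Res_{a=0}\Theta^{J,J'}da$ is admissible for $J$.
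\end{lemma}

\begin{proof}
The difference of two admissible series satisfies (i), and is regular at $m_4=0$ for $L_4=L+rA$ with $r\gg0$. The exponent $-L_4(L_4+L_0)$ tends to $-\infty$. So the polynomial in (i) vanishes for all large $r$, and hence for $r=0$.

By (\ref{W0}), $\Res_{a=0}W_D\,da$ satisfies (i). Since $\Theta^{J,J'}$ is odd, $Z^{J'}_{\ab,4}-Z^{J}_{\ab,4}$ is the sum of its residues at $a=\pm m_4$. The sum of the residues at $0,\pm m_4$ is an integral over a fixed small circle, and so it is regular at $m_4=0$. This gives (ii).
\end{proof}

In particular we recover the known wall-crossing formula \cite{GNY1,Mo}
\begin{equation}\label{wall}
Z^J-Z^{J'}=-\Res_{a=0}\Theta^{J,J'}da .
\end{equation}
By a \emph{ruling} we mean the fiber class $F$ of a morphism $X\to\CP^1$ with general fiber $\CP^1$. Suppose that $c_1F$ is odd. For fixed $c_2$ and $r\gg0$, a $(J+rF)$-stable sheaf is semistable on the generic fiber \cite[Theorem 5.3.2]{HL}, which is impossible in odd degree. Therefore
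\begin{equation}\label{ruled}
Z^J=-\Res_{a=0}\Theta^{J,F}da .
\end{equation}
Both formulas pass to $N<4$ by decoupling.

\section{The Seiberg-Witten curves}\label{S3}

\subsection{The curves and their differentials}\label{curves}
Let $\Sigma_u$ be the curve
\begin{equation}\label{cubic}
y^2=4x^3+A_2x^2+A_4x+y_0^2,
\end{equation}
where
\begin{equation}\label{coeffs}
\begin{gathered}
y_0=-\frac{P_1+P_3u}{\epsilon^2},\qquad A_2=\frac{4(P_2+(1+P_4)u)}{\epsilon}+4\gamma^2,\\
A_4=\frac{4(P_0+P_2u+P_4u^2)}{\epsilon^2}-4\gamma y_0 .
\end{gathered}
\end{equation}
With $w=\xi^2-u-\epsilon x$, this is a Weierstrass model of the usual curve $w+P(\xi)/w=(1+P_4)\xi^2+P_3\xi+P_2-\epsilon u$ of \cite{SW,NO}. It contains the points
\[
Q_0=(0,y_0),\qquad Q_j=\big(x_j,\,2(m_j+\gamma)x_j-y_0\big),\quad x_j=(m_j^2-u)/\epsilon .
\]

A \emph{frame} at $u$ consists of $h$ and $\tau$ such that $dx/y$ has period lattice $\frac{2\pi i}{h}(\Z+\Z\tau)$, together with elliptic logarithms $z_i$ of the $Q_i$. We put $q=e^{2\pi i\tau}$ and
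\[
\theta(z)=\frac1{h\eta^3}\sum_{d\in\Z}(-1)^dq^{(d+\frac12)^2/2}e^{(d+\frac12)hz},\qquad \zeta=\theta'/\theta .
\]
Thus $\theta(z)e^{-E_2h^2z^2/24}$ is the Weierstrass sigma function, and the discriminant is $\Delta=h^{12}\eta^{24}$. Let $\bz=S+\sum_{i=0}^Nz_iL_i$, and let
\begin{equation}\label{contact}
\mathcal C=e^{pu+TS^2+\gamma KS+\sum_iT_iL_iS}\prod_{i=0}^N\varphi_i^{L_i(L_i+K)/2}\prod_{0\le i\le j\le N}C_{ij}^{L_iL_j}.
\end{equation}
Here $\varphi_0=-\epsilon^2$, $\varphi_j=\epsilon$ for $j\ge1$, and
\begin{equation}\label{couplings}
\begin{gathered}
T=\frac{E_2h^2-A_2}{24}=\frac{\zeta'(z_0)}2,\qquad T_i=\zeta(z_i)+m_i+\gamma,\qquad C_{ii}=-\frac{\theta(z_i)}\epsilon,\\
C_{0j}=\frac{\theta(z_0)\theta(z_j)}{\theta(z_j-z_0)},\qquad
C_{ij}=(m_j-m_i)\frac{\theta(z_i)\theta(z_j)}{\theta(z_j-z_i)}\quad(1\le i<j).
\end{gathered}
\end{equation}
Finally, we define
\begin{equation}\label{Omega}
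\Omega_D=-\epsilon^4h\,(\epsilon h\eta^3)^\sigma\,\mathcal C\,(-1)^{DK}q^{-\nu^2/2}e^{h\nu\bz}\,du .
\end{equation}

\begin{theorem}\label{WOmega}
There is a series $u=a^2+O(\Lambda)$ in $\Q[m,a^{\pm2}][[\Lambda]]$ such that $W_D\,da=\Omega_D$ for all $X$ and $D$. The right side is taken in a formal frame, that is, a Tate parametrization, in which $h=du/da$ and
\begin{equation}\label{weak}
q\sim\frac{P(a)P(-a)}{(2a)^8},\quad e^{hz_0}\sim\frac{P(-a)}{(2a)^4},\quad e^{hz_j}\sim\frac{m_j-a}{m_j+a},\quad e^{2hz_0}=q\prod_{j\ge1}e^{hz_j}.
\end{equation}
Here $\sim$ means equality up to a factor $1+O(\Lambda)$.
\end{theorem}

By decoupling it is enough to prove this for $N=4$, which we assume in the next three subsections. There the letters $u,h,q,z_i,T,T_i,\gamma,\varphi_i,C_{ij}$ denote \emph{unknown} series, until we have shown that they have the values above.

\subsection{Universal series}
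The series $W_D^{\inst}$ makes sense for any smooth projective surface, and it is multiplicative under disjoint unions. By \cite[Theorems 4.1 and 4.2]{EGL}, in the form for products of Hilbert schemes in \cite[Section 5]{GNY1}, its logarithm is a universal linear function of $p$, of $\chi(\mathcal O_X)$, and of the intersection numbers of $\nu,K,S,L_0,\dots,L_4$. The exponents in (\ref{W0}) are affine in these numbers, and $(-1)^{\chi(D'-D)}=-(-1)^{DK+L_0(L_0+K)/2}$. After adjoining roots of $\Lambda$ and $m_j\pm a$, we may therefore write
\begin{equation}\label{shape}
W_D=\mathsf A\,\mathsf B^\sigma\,\mathcal C\,(-1)^{DK}q^{-\nu^2/2}e^{h\nu\bz+\delta\nu K},
\end{equation}
with $\mathcal C$ of the form (\ref{contact}). Formula (\ref{W0}) gives the leading terms in (\ref{weak}), and also $u\sim a^2$, $h\sim2a$, $\mathsf A\sim-4a^2$, $\mathsf B^8\sim P(a)P(-a)$ and $\delta=O(\Lambda)$. The symmetry $D\leftrightarrow D'$ shows that $u$ is even in $a$.

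The twist $(D,L_0,L_j)\mapsto(D+A,L_0+2A,L_j-A)$ multiplies $W_D$ by $\Lambda^{-A(A+L_0)}$. Comparing the coefficients of $\nu A$ in the logarithms gives the last relation in (\ref{weak}).

To see that $h=du/da$, take $\CP^1\times\CP^1$ with its rulings $F,G$, and let $c_1=L_j=0$, $D=lF$ and $S=sG$. Torus localization writes the equivariant version of $\log W^{\inst}_D$ as a sum over the four fixed points $x$:
\[
\sum_xf_x\big(a+lF|_x,\ \log\Lambda-sG|_x-pF|_xG|_x\big).
\]
The coefficient of $ls$ is thus the $a$-derivative of the coefficient of $p$. This remains true in the non-equivariant limit, and it is also true for $\log W_D^0$.

Now consider the blowup of type $n$. The ratio $b_d=\widehat W_{D-dE}/W_D$ does not depend on $X$ or $D$. Put $\ell=d+\frac12$, $n\cdot z=\sum n_iz_i$, and $g(n)=\prod\varphi_i^{-n_i(n_i-1)/2}\prod C_{ij}^{-n_in_j}$. Then (\ref{shape}) gives
\begin{equation}\label{bd}
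b_d=\mathsf B^{-1}g(n)\,e^{-Tt^2+(\gamma-\sum n_iT_i)t}\,(-1)^dq^{\ell^2/2}e^{-\ell(ht+h\,n\cdot z-\delta)}.
\end{equation}
With $c=-h\eta^3/\mathsf B$, we obtain
\begin{equation}\label{Bn}
\B_n(t):=\sum_db_d=c\,g(n)\,e^{-Tt^2+(\gamma-\sum n_iT_i)t}\,\theta(t+n\cdot z-\delta/h).
\end{equation}
On the other hand, put $d'=n_0-1-d$ and $\langle d\rangle=d(d+1)/2\ge0$. Then $b_d=b_d^0b_d^{\inst}$, where $b_d^{\inst}\in1+\Lambda\Q[m,a^{\pm1},t][[\Lambda]]$ and
\begin{equation}\label{b0}
b_d^0=\frac{\Lambda^{\langle d\rangle+\langle d'\rangle}e^{-a(d-d')t}}{(2a)^{\langle d-d'\rangle}(-2a)^{\langle d'-d\rangle}}
\prod_{j\ge1}(m_j+a)^{\langle d+n_j\rangle}(m_j-a)^{\langle d'+n_j\rangle}.
\end{equation}
Give $a,m_j,u,t,\Lambda$ the degrees $1,1,2,-1,0$. A dimension count shows that $b_d^{\inst}$ has degree $0$. So $\B_n$ is homogeneous of degree $\sum_{j\ge1}(n_j+n_0/2)^2-1$.

\subsection{The blowup factors}

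\begin{lemma}\label{poly}
We have $\B_n(t)\in\Q[m,u][[\Lambda,t]]$, and $\delta=0$.
\end{lemma}

\begin{proof}
Take $\CP^1\times\CP^1$ with $L_0=F+G$, $L_j=0$ and $S=sF$, and write $\Theta^{G,F}=e^{pu}\Theta_0$. Its terms have $\nu=rF+r'G$, with $r\ge1$, $r'\le0$ or with $r\le0$, $r'\ge1$. For these, $\chi(D)=rr'\le0$ and $\chi(D')=(1-r)(1-r')\le0$. So $\Theta_0$ has coefficients in $\Q[m,a^{\pm1}]$. The same series for the blowup of type $n$ is $\Theta_0\B_n$, which has the same property by (\ref{b0}). Both are odd in $a$. Hence $\Theta_0/h$ and $\Theta_0\B_n/h$ have coefficients in $\Q[m,u^{\pm1}]$.

Let $f$ be either of them. Applying (\ref{ruled}) to both rulings gives
\[
0=\Res_{a=0}e^{pu}f\,h\,da=2\Res_{u=0}e^{pu}f\,du .
\]
Thus $f$ contains no negative powers of $u$. Interchanging $F$ and $G$ shows that $\Theta_0$ vanishes at $s=0$. Moreover $\Theta_0=-2\sinh(as)+O(\Lambda)$. So $\Theta_0/(hs)$ is a unit of $\Q[m,u][[\Lambda,s]]$, and the first claim follows.

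Since $\B_{\mathbf 0}(0)$ has degree $-1$, it is zero. Hence $\theta(\delta/h)=0$, and $\delta=O(\Lambda)$ forces $\delta=0$.
\end{proof}

Let $e_0,\dots,e_4$ be the standard basis of $\Z^5$. For distinct $j,l\ge1$, let $\Pi_{jl}$ be the locus $m_j=-a$, $m_l=a$.

\begin{lemma}\label{locus}
On $\Pi_{jl}$ we have $u=a^2$, and the series $\mathsf A/(-4a^2)$ and $\mathsf B^8/(P(a)P(-a))$ agree. Moreover, on $\Pi_{jl}$ we have $\B_n=b^0_{-n_j}$ if $n_0+n_j+n_l=1$, and $\B_n=0$ if $n_0+n_j+n_l=2$.
\end{lemma}

\begin{proof}
For $k>0$ the bundle $\mathcal O^{[k]}$ has a nowhere vanishing section. So on any surface, $W_D^{\inst}=1$ on $\Pi_{jl}$ when $D+L_j=D'+L_l=0$. Take $D,D',S$ and $L_1,\dots,L_4$ all zero, and vary the surface. We find that the coefficients of $p$ and of $\chi(\mathcal O_X)$ in $\log W_D^{\inst}$ vanish on $\Pi_{jl}$. Since $\sigma=K^2-8$ in (\ref{shape}), these are the first two claims.

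By (\ref{b0}), $b_d$ vanishes on $\Pi_{jl}$ unless $d+n_j$ and $d'+n_l$ both lie in $\{0,-1\}$. Their sum is $n_0+n_j+n_l-1$. If it is $1$, then no term survives. If it is $0$, then only $d=-n_j$ survives. In that case choose $D+L_j=D'+L_l=0$. The same equations then hold on $\widehat X$, and so $b_d^{\inst}=1$.
\end{proof}

\begin{lemma}\label{table}
For distinct $i,j\ge1$ we have
\begin{align*}
\B_{e_0}&=1+O(t^3),& \B_{e_0+e_j}&=m_j^2-u+O(t),\\
\B_{e_j}&=1-m_jt+O(t^2),& \B_{e_j\pm e_i}&=m_i\pm m_j+O(t),\\
\B_{e_0-e_j}&=1+O(t^2),& \B_{e_0-e_i-e_j}&=1+O(t).
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{poly}, each coefficient in question is a form of degree at most $2$ in $m$ and $u$, over $\Q[[\Lambda]]$. A form of degree $0$ is determined by its restriction to one locus $\Pi_{jl}$. A form of degree $1$ is determined by two distinct hyperplanes $m_j+m_l=0$. A form of degree $2$ is determined by all the loci: setting $a=0$ determines its part in the masses, and then the coefficient of $u$ follows.

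Lemma \ref{locus} and (\ref{b0}) verify the formulas on all loci for $e_0$ and $e_0+e_j$, on three for $e_j$ and $e_0-e_j$, on two for $e_j\pm e_i$, and on one for $e_0-e_i-e_j$.
\end{proof}

The first formula is a blowup equation of the kind found by Nakajima and Yoshioka \cite{NY,NY3}.

\subsection{Proof of Theorem \ref{WOmega}}
Put $\beta_n=\B_n(0)$ and $\gamma_n=\B_n'(0)/\B_n(0)$. By (\ref{Bn}),
\[
\beta_n=c\,g(n)\theta(n\cdot z),\qquad \beta_{-n}=-\beta_n\prod\varphi_i^{-n_i},\qquad \gamma_n=\zeta(n\cdot z)+\gamma-\sum n_iT_i .
\]
Taking $n=e_j-e_i$ shows that $\varphi_1=\dots=\varphi_4=:\varphi$. The twist by $A=-E$ gives $\B_{n+2e_0-e_1-\dots-e_4}=\Lambda^{n_0+1}\B_n$. Hence $\beta_{e_1+e_2-e_0}=\beta_{e_0-e_3-e_4}=1$, and taking $n=e_0-e_1-e_2$ gives $\varphi_0=-\varphi^2$. Both $c=\B_{\mathbf 0}'(0)$ and $\varphi^{-1}=-\beta_{-e_1}$ have degree $0$. So $\epsilon':=1/(c^2\varphi)$ depends only on $\Lambda$.

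\smallskip\noindent\emph{The curve.}
The functions $x(z)=\zeta'(z_0)-\zeta'(z)=\wp(z)-\wp(z_0)$ and $y(z)=x'(z)$ satisfy an equation of the form (\ref{cubic}), with $y_0=y(z_0)$. The classical identity
\[
\frac{\theta(z+z')\theta(z-z')}{\theta(z)^2\theta(z')^2}=\wp(z')-\wp(z),
\]
together with $\beta_{e_0}=1$, gives
\[
\beta_{e_0+n}\beta_{e_0-n}=-c^{-2}\beta_n\beta_{-n}\,x(n\cdot z).
\]
For $n=e_j$ and $n=e_0-e_j$, Lemma \ref{table} turns this into
\begin{equation}\label{xs}
x(z_j)=(m_j^2-u)/\epsilon',\qquad \beta_{2e_0-e_j}=-\epsilon'x(z_0-z_j).
\end{equation}
Next, $\gamma_{e_j}+\gamma_{e_0-e_j}-\gamma_{e_0}=-m_j$. So the addition theorems for $\zeta$ and $\wp$ give
\begin{equation}\label{slope}
\begin{gathered}
-m_j-\gamma=\zeta(z_j)+\zeta(z_0-z_j)-\zeta(z_0)=-\frac{y(z_j)+y_0}{2x(z_j)},\\
(m_j+\gamma)^2=x(z_j)+x(z_0-z_j)+A_2/4 .
\end{gathered}
\end{equation}
Substitute the first of these into (\ref{cubic}). We find that, with $x=(\xi^2-u)/\epsilon'$, the quartic
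\[
4x^2+A_2x+A_4-4x(\xi-\gamma)^2-4y_0(\xi-\gamma)
\]
vanishes at the four points $\xi=-m_j$. It therefore equals $4\epsilon'^{-2}\Lambda'\prod(\xi+m_j)$, where $\Lambda'=1-\epsilon'$. The coefficients of $\xi^3,\xi^2,\xi,1$ give in turn the values of $\gamma,A_2,y_0,A_4$ in (\ref{P}) and (\ref{coeffs}), with $\Lambda'$ in place of $\Lambda$.

To identify $\Lambda'$, specialize to $m=(-a,a,0,0)$. There $u=a^2$, $\gamma=x(z_1)=0$ and $A_2=4a^2/\epsilon'$. So (\ref{xs}) and (\ref{slope}) give $\beta_{2e_0-e_1}=\Lambda'a^2$, while Lemma \ref{locus} gives $\beta_{2e_0-e_1}=\Lambda a^2$. Thus $\Lambda'=\Lambda$. The curve is $\Sigma_u$, and $z_i$ is a logarithm of $Q_i$.

\smallskip\noindent\emph{The couplings.}
We use the classical identity
\[
\zeta(z)+\zeta(z')+\zeta(z'')-\zeta(z+z'+z'')=\frac{\theta(z+z')\theta(z'+z'')\theta(z''+z)}{\theta(z)\theta(z')\theta(z'')\theta(z+z'+z'')}
\]
at $(z_1,z_2,z_0-z_1-z_2)$. By Lemma \ref{table}, it reads
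\[
-m_1-m_2+\gamma_{e_0-e_1-e_2}-2\gamma=c\,(m_1+m_2).
\]
On $\Pi_{34}$ we have $\gamma_{e_0-e_1-e_2}=0$ and $2\gamma=\Lambda(m_1+m_2)/\epsilon$. Hence $c=-1/\epsilon$, $\varphi=\epsilon$ and $\mathsf B=\epsilon h\eta^3$. The values of $\beta_{e_i}$, $\beta_{e_i-e_j}$, $\gamma_{e_i}$ and $\B_{e_0}''(0)$ in Lemma \ref{table} now give (\ref{couplings}).

\smallskip\noindent\emph{The factor $\mathsf A$.}
Kronecker's identity states that
\[
\Big(\sum_{r\ge1,\,r'\le0}-\sum_{r\le0,\,r'\ge1}\Big)q^{-rr'}e^{h(rz_0+r'(z_0+s))}=-\frac{\theta(s)}{h\,\theta(z_0)\theta(z_0+s)} .
\]
For the series $\Theta_0$ in Lemma \ref{poly}, we have $\mathcal C=C_{00}^2/\varphi_0$ at $p=s=0$. So the coefficient of $s$ in $\Theta_0/h$ is $\mathsf A/(\epsilon^4h^2)$. It is polynomial in $m$ and $u$, and it has degree $0$. It therefore depends only on $\Lambda$.

To evaluate it, take the masses $(-m,m,0,0)$. The curve is then
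\[
y^2=4x(x+u/\epsilon)\big(x+\Lambda(u-m^2)/\epsilon\big),
\]
and
\[
\frac{\mathsf B^8}{P(a)P(-a)}=\frac{\epsilon^8\Delta}{h^4P(a)P(-a)}
=\frac{16\epsilon^2u^2(u-m^2)^2(u-\Lambda(u-m^2))^2}{h^4a^4(a^2-m^2)^2}.
\]
As $a\to m$, we have $u\to m^2$, $q\to0$, $h^2\to A_2=4m^2/\epsilon$, and $(u-m^2)/(a^2-m^2)\to h/2m$. So the limit is $\epsilon^3$. By Lemma \ref{locus}, $\mathsf A=-4m^2\epsilon^3=-\epsilon^4h^2$ at this point. Hence $\mathsf A=-\epsilon^4h^2$ everywhere, and the theorem follows from (\ref{shape}). \qed

\subsection{The blowup formula}
Let $N=4$, and let $u$ act on generating functions as $\partial/\partial p$. Effective classes on $\widehat X$ push forward to effective classes, and $\chi(D-dE)\le\chi(D)$. So $\kappa(D-dE)=\kappa(D)$ whenever the left side is defined. For a positive class $J$ pulled back from $X$, it follows that
\begin{equation}\label{blowab}
\widehat Z^J_{\ab,j}=\B_nZ^J_{\ab,j}.
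\end{equation}

We claim that the series (\ref{even}) is admissible. It is enough to show that $Z_{\ab,4}$ satisfies the same formula (\ref{even}). For $n=\mathbf 0$ and large $r$, the sign of $(\lambda-\ell E)(rJ-E)$ is $\sgn\lambda J$ if $\lambda J\ne0$, and is $-\sgn\ell$ otherwise. By (\ref{bd}), $\Coeff_{t^1}[e^{-\gamma t}b_d]$ is even in $\ell$, and its sum over $d$ is $-1/\epsilon$. So the terms with $\sgn\ell$ cancel, which proves the claim.

By Lemma \ref{unique}, every positive class $J$ now has a unique admissible series, which we call $Z^J$. For $N<4$ we define $Z^J$ by decoupling. Formulas (\ref{wall}) and (\ref{ruled}) hold for all positive $J$.

\begin{proposition}\label{blowup}
For $N\le4$ and every positive $J$, the blowup of type $n$ satisfies $\widehat Z^J=\B_nZ^J$ and $\widehat Z^J_{\ab}=\B_nZ^J_{\ab}$.
\end{proposition}

\begin{proof}
The proof of (\ref{blowab}) works for all $N$. For $N=4$ and fixed $n$, the series $\widehat Z^J-\B_nZ^J$ satisfies (i). By (\ref{blowab}) and Lemma \ref{poly}, it is regular at $m_4=0$ for $L_4=L+rJ$ with $r\gg0$. So it vanishes, as in Lemma \ref{unique}. Decoupling gives the other cases.
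\end{proof}

For $N=0$ this is the formula of Fintushel and Stern \cite{FS}.

\section{The $u$-plane integral}\label{S4}

From now on $\Lambda\ne0$ and the masses are complex numbers, and $|\Lambda|$ is small if $N=4$. \emph{Generic} means outside a proper analytic subset. In particular we assume that $m_j\ne0$, that $m_i\neq\pm m_j$, and that $\Delta(u)$ has only simple zeros, as it does generically \cite{SW}. The points $Q_i$ are then distinct for every $u$. Indeed $x_i\ne x_j$, and $Q_0=Q_j$ would force $P(m_j)=0$. Also, no $Q_i$ is the origin.

\subsection{The cusps}
Let $\Delta(u_*)=0$. The total space of the family is smooth over $u_*$, so the sections $Q_i$ miss the node. Near $u_*$ there is therefore a frame in which $q$ is a local coordinate, $h$ is holomorphic and nonzero, and the $z_i$ are holomorphic. In this frame the $C_{ij}$ are units, and
\begin{equation}\label{order}
\Omega_D=q^{-\chi(D)}\cdot(\text{a holomorphic form}).
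\end{equation}
We define, by a finite sum,
\[
Z^J_{\SW}=\sum_{u_*}\ \sum_{\chi(D)\ge1}\big(\kappa(D)-\sgn\nu J\big)\Res_{u=u_*}\Omega_D .
\]
When $J$ is ample and $\nu J\ne0$, the number $\frac12(\kappa(D)-\sgn\nu J)$ is the Seiberg-Witten invariant of the class $2\nu$ for a K\"ahler metric in the class $J$ \cite{FM}.

Near $u=\infty$ we use the frame (\ref{weak}). Its series converge. Indeed, by homogeneity we may put $u=1$. At $\Lambda=m=0$ the curve is the nodal cubic $y^2=4x^2(x+1)$, and $Q_j=(-1,0)$ is a smooth point for $j\ge1$. So $h/\sqrt u$, $\Lambda^{-2}u^{4-N}q$ and $e^{hz_j}$ are holomorphic and nonzero functions of $(\Lambda u^{(N-4)/2},m/\sqrt u)$ near the origin. As $u\to\infty$, the point $Q_j$ tends to a two-torsion point, and $e^{hz_j}\to-1$. If $N\le 3$, then $u=\infty$ is a cusp. If $N=4$, then $\tau$ tends to a finite limit $\tau_0$ which depends only on $\Lambda$.

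\subsection{The regularized integral}
Put $Y=\operatorname{Im}\tau$, $\Er(x)=2\int_0^xe^{-\pi t^2}dt$, and
\[
\bb=\frac1{4\pi Y}\Big(h\bz+\sum_i\overline{hz_i}\,L_i\Big),\qquad
\psi_D=\Er\Big(\sqrt{2Y/J^2}\ (\nu+\bb)J\Big).
\]
The \emph{$u$-plane integral} is
\begin{equation}\label{uplane}
Z^J_{\UP}=\frac i{2\pi}\int^{\mathrm{reg}}_{\C}\sum_D\bar\partial\psi_D\wedge\Omega_D .
\end{equation}
It is computed coefficientwise in $p$ and $S$. Following \cite{MW}, we remove the region $Y>R$ at each cusp, and the region $|u|>R$ if $N=4$, and we let $R\to\infty$.

We shall prove that the integrand does not depend on the frame and that the limit exists. For $N=4$, we shall see that the result is a holomorphic function of $\Lambda$, $m$ and $\bar\tau_0$. Its \emph{holomorphic part} $Z^{J,+}_{\UP}$ is the limit as $\bar\tau_0\to-i\infty$ with $\Lambda$ and $m$ fixed.

\begin{remark}
We have $h^{1+\sigma}\eta^{3\sigma}du=(du/da)^{e(X)/2}\Delta^{\sigma/8}da$, which is the measure of Moore and Witten, and the sum over $D$ is their Siegel theta function. The factors $T_i$ and $C_{ij}$ play the role of the flux couplings of \cite{AFM}. The physics literature varies in its normalization of $u$ and in factors independent of $u$. Formula (\ref{Omega}) fixes these choices.
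\end{remark}

\begin{lemma}\label{descent}
Let $J$ be a positive class on $X$. If (\ref{uplane}) is well defined and (\ref{MWformula}) holds for $J$ on a blowup of some type $n$, then the same is true on $X$.
\end{lemma}

\begin{proof}
Write $\B_n(t)=\sum B_kt^k$. By Lemma \ref{poly} and homogeneity, $B_k\in\mathbb F[u]$. Here $\mathbb F=\C(\Lambda,m)$ if $N\le3$, and $\mathbb F$ is the fraction field of $\C\{\Lambda\}[m]$ if $N=4$. By analytic continuation, (\ref{Bn}) holds at every $u$; the transformation rules in the proof of Lemma \ref{single} show that its right side does not depend on the frame. For generic parameters, that side is not identically zero in $t$ for any $u$, including $u=u_*$. So the $B_k$ have no common factor, and there is a finite relation $\sum a_kB_k=1$ with $a_k\in\mathbb F[u]$.

We have $\psi_{D-dE}=\psi_D$ and $\sum_d\widehat\Omega_{D-dE}=\B_n\Omega_D$. So blowing up multiplies the integrand of (\ref{uplane}), and also $Z^J_{\SW}$, by $\B_n$. By Proposition \ref{blowup}, the operator $\sum a_k(\partial/\partial p)\Coeff_{t^k}$ carries each term of (\ref{MWformula}) for $\widehat X$ to the same term for $X$.
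\end{proof}

\section{Work of Zwegers and ruled surfaces}\label{S5}

In this section $J$ is positive, and $X$ has a ruling $F$ with
\begin{equation}\label{good}
L_0F=1,\qquad L_jF=0\quad(j\ge1).
\end{equation}
Since $KF=-2$, the number $c_1F$ is odd and $\nu F$ is an integer.

For $\bv\in H^2(X,\C)$ put $\bb=\operatorname{Re}\bv/(2\pi Y)$, and define $\psi_D$ using this $\bb$. Zwegers \cite[Chapter 2]{Z} proves that
\[
\widehat\Theta(\bv,\tau)=\sum_D\big(\psi_D-\sgn(\nu+\bb)F\big)(-1)^{DK}q^{-\nu^2/2}e^{\nu\bv}
\]
converges for $\bb F\notin\Z$, and that $\widehat\Theta(\bv/\tau,-1/\tau)$ is a constant multiple of $\tau^{b_2/2}e^{-\bv^2/4\pi i\tau}\widehat\Theta(\bv,\tau)$. Replacing $\nu$ by $\nu+F$ multiplies the exponential by $q^{-\nu F}e^{\bv F}$. Summing these geometric series, as in \cite{GZ}, extends $\widehat\Theta$ real analytically to all $\bv$ with $\bv F\notin2\pi i(\Z+\Z\tau)$.

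We put $\bv=h\bz$, expand in $S$ and $\bar S$, and set $\bar S=0$. This recovers the $\psi_D$ of Section \ref{S4}, and it defines the form
\[
\Xi=\frac12\sum_D\big(\psi_D-\sgn(\nu+\bb)F\big)\Omega_D .
\]

\begin{lemma}\label{single}
The form $\Xi$ does not depend on the frame, and it is smooth where $\Delta\ne0$. Moreover, $d\Xi=\frac12\sum_D\bar\partial\psi_D\wedge\Omega_D$.
\end{lemma}

\begin{proof}
Let $\omega$ be a period, so that $\theta(z+\omega)=\pm e^{\alpha(z+\omega/2)}\theta(z)$ for some $\alpha$. By (\ref{couplings}), replacing $z_i$ by $z_i+\omega$ multiplies $\mathcal C$ by $(\pm1)^{L_i^2}e^{\alpha(\bz L_i+\omega L_i^2/2)}$. Shifting $\nu$ by a multiple of $L_i$ shows that $\widehat\Theta$ is multiplied by the inverse factor.

The form $\Xi$ is invariant under $\tau\mapsto\tau+1$, since $\chi(D)\in\Z$. Under $(h,\tau)\mapsto(h/\tau,-1/\tau)$, the function $\theta(z)$ is multiplied by $e^{h^2z^2/4\pi i\tau}$. Hence $\mathcal C$ is multiplied by $e^{h^2\bz^2/4\pi i\tau}$, which cancels the exponential from $\widehat\Theta$. The total weight is $-(1+\sigma)+3\sigma/2+b_2/2=0$. So $\mathrm{SL}_2(\Z)$ acts on $\Xi$ by a character. It is trivial, because this group is generated by the conjugates of $\tau\mapsto\tau+1$.

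At $S=0$ we have $\bz F=z_0$, which is not a period. So $\Xi$ has no poles, and the formula for $d\Xi$ follows.
\end{proof}

\begin{lemma}\label{boundary}
Put $\bb_*=0$ at a finite cusp, and $\bb_*=-L_0/2$ at $u=\infty$. At a cusp, the integral of
\[
\sum_D\big(\psi_D-\sgn(\nu+\bb_*)J\big)\Omega_D
\]
over the boundary circle tends to $0$ as $R\to\infty$. If $N=4$, the integral over $|u|=R$ has a limit which is holomorphic in $\Lambda,m,\bar\tau_0$, and whose holomorphic part is $0$.
\end{lemma}

\begin{proof}
Take the coordinate $w=q$ at a finite cusp. At infinity take $w=q^{1/(8-2N)}$, a coordinate on the double cover. The boundary is a circle $|w|=\rho$, on which $Y=R$. We have $\bb=\bb_*+f(w,\bar w)/Y$, where $f$ is holomorphic for $w$ in a punctured disc and $\bar w$ in a disc. At infinity this follows from the last relation in (\ref{weak}), which gives
\[
4\pi f=hS+\sum_{j\ge1}(hz_j+\overline{hz_j})(L_j+L_0/2).
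\]

In each term, replace $Y$ by the constant $R$ and $\bar w$ by $\rho^2/w$. The term becomes holomorphic on an annulus $\rho\le|w|\le\rho_0$, with $\rho_0$ fixed, and we move the contour to $|w|=\rho_0$. Put $x_D=(\nu+\bb_*)J/\sqrt{J^2}$; its nonzero values are bounded away from $0$. On the new contour, $\psi_D-\sgn x_D$ is $O(e^{-\pi Rx_D^2})$ if $x_D\ne0$, and $O(R^{-1/2})$ if $x_D=0$, uniformly in $D$. There $|\Omega_D|\ll e^{\pi Y_0\nu^2+O(\|\nu\|)}$ with $Y_0$ fixed, and $J^\perp$ is negative definite. So the sum tends to $0$ by dominated convergence.

If $N=4$, replace $\bar u$ by $R^2/u$ and move the contour to a fixed large circle. As $R\to\infty$, the function $Y$ becomes $(\tau-\bar\tau_0)/2i$, and $\overline{hz_j}$ becomes a constant odd multiple of $\pi i$. This gives the limit. As $\bar\tau_0\to-i\infty$, it tends to $0$ by the same estimate.
\end{proof}

\begin{proposition}\label{ruledcase}
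If (\ref{good}) holds, then (\ref{uplane}) is well defined and (\ref{MWformula}) holds for every positive $J$.
\end{proposition}

\begin{proof}
By Lemma \ref{single} and Stokes' theorem,
\[
Z^J_{\UP}=\lim_{R\to\infty}\frac i\pi\Big(\oint_\infty\Xi-\sum_{u_*}\oint_{u_*}\Xi\Big),
\]
with all circles counterclockwise. By Lemma \ref{boundary}, we obtain $Z^{J,+}_{\UP}$ on replacing $\psi_D$ by $\sgn\nu J$ at $u_*$, and by $\sgn\lambda J$ at infinity.

Since $F$ is nef and $KF=-2$, we have
\begin{equation}\label{nef}
\chi(D)\ge1\quad\Longrightarrow\quad\kappa(D)\,\nu F\ge1 .
\end{equation}
At $u_*$ we have $\bb\to0$. By (\ref{order}), only the terms with $\chi(D)\ge1$ can have poles there. The terms with $\nu F=0$ sum to geometric series with denominator $1-e^{h\bz F}$, which is a unit. So by (\ref{nef}), the finite cusps contribute $-Z^J_{\SW}$.

At infinity we have $\bb F\to-\frac12$, and so $\sgn(\nu+\bb)F=\sgn\lambda F$. The resulting integral is meromorphic at $\Lambda=0$. A large circle in the $a$-plane covers one in the $u$-plane twice. By Theorem \ref{WOmega}, the Laurent expansion is therefore
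\[
\frac i{2\pi}\oint\Theta^{J,F}da=-\Res_{a=0}\Theta^{J,F}da-2\sum_{j\ge1}\Res_{a=-m_j}\Theta^{J,F}da .
\]
The first term is $Z^J$, by (\ref{ruled}). If $W_D$ has a pole at $a=-m_j$, then $\chi(D+L_j)\ge1$. In that case (\ref{good}) and (\ref{nef}) show that $\lambda F=\nu F-\frac12$ has the sign $\kappa(D+L_j)$. So the second term is $Z^J_{\ab}$.
\end{proof}

\section{Proof of Theorem \ref{main} and some numerical examples}\label{S6}

\subsection{Proof of Theorem \ref{main}}
The vanishing statements follow from the definitions, since effective classes have non-negative degree. We prove (\ref{MWformula}) for every positive $J$.

Suppose first that $X$ is rational. By Lemma \ref{descent} we may blow up, and so we may assume that there is a birational morphism $X\to\CP^2$. Blow up one more general point. Then $F=H-E$ is a ruling with $FE=1$, and we can choose the type $n$ so that (\ref{good}) holds. Proposition \ref{ruledcase} and Lemma \ref{descent} settle this case.

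Now suppose that $X$ is not rational. Its minimal model $X_0$ has a nef canonical class $K_0$, and $K_0^2\ge0$. By Lemma \ref{descent}, we may assume that $X$ is an iterated blowup of a surface with $K^2=-1$. We regard $\kappa$ as an odd function $\kappa_X$ of the characteristic vectors $v=2\nu$ with $v^2\ge K^2$. A \emph{marked} surface is a surface $X'$ with an isometry $H^2(X',\Z)\cong H^2(X,\Z)$ that preserves positive classes.

\begin{lemma}\label{affine}
There are finitely many marked rational surfaces $X'$, and integers $\alpha_{X'}$ with sum $1$, such that $\kappa_X=\sum\alpha_{X'}\kappa_{X'}$.
\end{lemma}

\begin{proof}
Since $\kappa(D-dE)=\kappa(D)$, such a relation persists when all the surfaces are blown up. So we may assume that $K^2=-1$. The lattice is then odd and unimodular of signature $(1,10)$.

Let $A$ be ample. We claim that $\kappa_X(v)=\sgn vA$ when $v^2>0$. Otherwise there is an effective $D$ such that $K-2D$ is positive. Let $D_0$ be its image on $X_0$. Then $v_0=K_0-2D_0$ is positive, $v_0^2>K_0^2$, and $0\le v_0K_0\le K_0^2$. The Hodge index theorem gives $(v_0K_0)^2\ge v_0^2K_0^2$. Hence $K_0^2=v_0K_0=0$, and so $K_0=0$. Then $-D_0$ is positive, which is absurd.

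Since $v^2\equiv-1\pmod 8$, the remaining vectors have $v^2=-1$. If $\kappa_X(v)\ne\sgn vA$, then $|vA|\le|KA|$, and only finitely many of them satisfy this bound.

The hyperplanes $v^\perp$, for characteristic $v$ with $v^2=-1$, form a locally finite arrangement in the positive cone. The reflections $x\mapsto x+2(xv)v$ are integral and preserve this arrangement. The group they generate is therefore transitive on its chambers. The blowup $X'$ of $\CP^2$ at ten points has the same lattice as $X$. It has an ample class $A'$ with $K_{X'}A'<0$, and so $\kappa_{X'}(v)=\sgn vA'$. By changing the marking, we see that the sign function of every chamber is of the form $\kappa_{X'}$.

For one such $X'$, the odd function $\kappa_X-\kappa_{X'}$ is supported on finitely many pairs $\pm v$ with $v^2=-1$, where its values are $\pm2$. For each such pair, two chambers adjacent along $v^\perp$ have sign functions which differ exactly at $\pm v$. Adding these differences to $\kappa_{X'}$ proves the lemma.
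\end{proof}

On each $X'$ we use the same $J,S,L_0,\dots,L_N$, so that its first Chern class is $L_0+K_{X'}$. Write $K_X-K_{X'}=2A$. By (\ref{Omega}) and Theorem \ref{WOmega}, for a given $\nu$ both $\Omega_D$ and $W_D$ on $X$ are obtained from those on $X'$ by multiplying by
\[
\varpi_{X'}=(-1)^{AK_{X'}}e^{2\gamma AS}\prod_i\varphi_i^{AL_i}.
\]
This factor does not depend on $\nu$ or $u$. By Lemma \ref{affine}, the relation
\begin{equation}\label{linear}
Z(X)=\sum\alpha_{X'}\varpi_{X'}Z(X')
\end{equation}
holds when $Z$ is $Z^{J,+}_{\UP}$, $Z^J_{\SW}$ or $Z^J_{\ab,j}$.

For $N=4$, the coefficients of $\varpi_{X'}$ are polynomial in $m$ and $L_4$. So the right side of (\ref{linear}), formed with $Z=Z^J$, is admissible on $X$. By Lemma \ref{unique}, the relation also holds for $Z^J$. By decoupling, it does so for all $N$. Thus (\ref{MWformula}) for $X$ follows from the rational case. \qed

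\subsection{Proofs of Theorem \ref{plane} and Corollary \ref{massless}}
Take $X=\CP^2$, $J=H$, $S=sH$ and all $L_i=0$. Then $c_1=-3H$, the series in Theorem \ref{plane} is $Z^H$, and $Z^H_{\ab}=Z^H_{\SW}=0$. Jacobi's formula for $\eta^3$ reduces (\ref{uplane}) to
\begin{equation}\label{uP2}
Z^H_{\UP}=\frac{\epsilon^5e^{-3\gamma s}}{2\sqrt2\,\pi}\int^{\mathrm{reg}}_{\C}\frac{du\wedge d\bar\tau}{\sqrt Y}\,h^2|\eta|^6\,e^{pu+(T-h^2/8\pi Y)s^2}.
\end{equation}
This makes sense for all masses, if we also remove shrinking discs around the additive fibers.

The completion of $\mathcal H/12$ is
\[
G=\frac{\mathcal H}{12}+\frac12\sum_{\nu\in\Z+\frac12}(-1)^{\nu-\frac12}\big(\sgn\nu-\Er(\nu\sqrt{2Y})\big)q^{-\nu^2/2},
\]
and $\eta^3G$ has weight $2$ on $\mathrm{SL}_2(\Z)$ (see \cite[Section 7]{DMZ}). Consider
\[
\Xi=-\epsilon^5h^2\eta^3e^{pu+Ts^2-3\gamma s}\sum_{j\ge0}\frac{(hs)^{2j}}{(2j)!}\Big(-2q\frac{\partial}{\partial q}\Big)^jG\ du .
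\]
The sum is the Cohen-Kuznetsov series of $G$, and the term $E_2h^2/24$ in $T$ cancels its exponential automorphy factor (cf. \cite[Section 9]{MW} and \cite[Section 4]{MO}). So $\Xi$ does not depend on the frame. We have $\partial G/\partial\bar\tau=-i\,\overline{\eta^3}/(2\sqrt{2Y})$, and the operator above sends $Y^{-1/2}$ to $Y^{-1/2}e^{-h^2s^2/8\pi Y}$. Hence $Z^H_{\UP}=\frac i\pi\int^{\mathrm{reg}}d\Xi$.

Near a finite singular fiber of any type, choose $\tau$ in the standard fundamental domain. Then $h$ is bounded, since $h^4E_4$ and $h^6E_6$ are polynomials in $u$. So each coefficient of $\Xi/du$ is bounded, and these fibers contribute nothing. At infinity, the argument of Lemma \ref{boundary} replaces $G$ by $\mathcal H/12$. Thus $Z^{H,+}_{\UP}$ equals (\ref{closed}) for all masses.

By Theorem \ref{main}, (\ref{closed}) equals $Z^H$ for generic masses. At each order in $\Lambda,p,s$, both are polynomial in the masses. This proves Theorem \ref{plane}.

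For the corollary, let $U$ be the coordinate on the base and $\omega$ the half-period used in \cite{MO}. Set the masses to zero. For $N=2$ put $\Lambda=4$ and $u=2-2U$. For $N=3$ put $\Lambda^2=-32$ and $u=-1-2U$. Substitution in (\ref{coeffs}) shows that the invariants $g_2$ and $g_3$ of $\Sigma_u$ are $8^2$ and $8^3$ times those of \cite[Lemma 4.1]{MO}. Hence $h^2=-8\pi^2/\omega^2$. Our $T$ is their contact term minus $1$ for $N=2$, and plus $1$ for $N=3$. After the substitution $(p,s)\mapsto(-p,-s)$, formula (\ref{uP2}) therefore becomes $-e^{-2p-s^2}\mathbf Z^2_{\UP}$ and $-e^{p+s^2+3\Lambda s/2}\mathbf Z^3_{\UP}$ respectively. \qed

\subsection{Examples}

\begin{example}
Up to terms of order $\Lambda^3$, the periods of (\ref{cubic}) give
\[
h^2=A_2-\frac{6A_4}{A_2}+\frac{30y_0^2}{A_2^2}-\frac{51A_4^2}{2A_2^3},\qquad q=\frac{A_4^2-4A_2y_0^2}{16A_2^4}.
\]
At $p=s=0$, formula (\ref{closed}) becomes
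\[
P_0+\frac3{16}P_2^2-\frac38P_1P_3-\frac{21}8P_0P_4+O(\Lambda^3).
\]
The first term reflects the fact that $M(-1,1)$ is a point. The others say that, on the fourfold $M(-1,2)$,
\[
\int c_2(V)^2=\frac3{16},\qquad\int c_1(V)^2c_2(V)=0,\qquad\int c_1(V)^4=-3 .
\]
Corollary \ref{massless} gives $\mathbf Z^2_{\UP}(0,0)=-4^2\cdot\frac3{16}=-3$, as tabulated in \cite{MO}.
\end{example}

\begin{example}
Let $N=3$ with zero masses, and put $r=\Lambda^2/256u$. Then
\[
q=-r-8r^2+\cdots,\quad h^2=4u(1-8r-24r^2+\cdots),\quad \eta^3\mathcal H=-1+48q+96q^2+\cdots .
\]
Theorem \ref{plane} gives $\int_{M(-1,4)}c_4(V)^3=5/4096$. Multiplying by $-(-32)^2$, we recover the value $\mathbf Z^3_{\UP}(0,0)=-5/4$ of \cite{MO}.
\end{example}

\end{document}
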